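\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cU{{\mathcal U}}
\def\cX{{\mathcal X}}
\def\fM{{\mathfrak M}}
\def\Mor{\mathrm{Mor}}
\def\Sing{\mathrm{Sing}}
\def\Spec{\mathrm{Spec}}

\title{Deformation invariance of the families \\ of rational curves on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14H10. Secondary: 14J45, 14D06.}

\begin{document}

\begin{abstract}
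We prove that, in every degree, the set of families of rational curves through a general point of a Fano manifold is unchanged by smooth deformations, provided that certain obstructed curves of anticanonical degree one do not cover a divisor. The condition is automatic in index at least two. Irreducibility theorems for one member of a family of such manifolds therefore hold for all members. With no condition on curves of degree one, and even for terminal degenerations, we show that no family is lost in the limit. We also prove the invariance of the low degree cohomology of these spaces of curves.
\end{abstract}

\maketitle

\section{Introduction}

A Fano manifold is covered by rational curves, and a basic problem is to list the families that these curves form. Geometric Manin's conjecture \cite{LT19} predicts the answer in large degree. The standard approach, which goes back to Harris, Roth and Starr \cite{HRS04}, is an induction on the degree by Bend and Break. It needs control of the non-free curves, and so it often applies only to a general member of a family of Fano manifolds. This is the case for the theorem of Riedl and Yang on hypersurfaces \cite{RY19}, and for the theorem of Shimizu and Tanimoto on del Pezzo threefolds of degree one \cite{ST22}, which was the starting point of this paper.

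On special members the non-free curves can form new components of excess dimension. It is much less clear what happens to the families that cover the variety. They are not proper. Under specialization such a family might turn into a family of reducible curves, or it might split into several families. Results valid for all smooth members have been obtained through a detailed study of particular classes of varieties. Examples are cubic hypersurfaces \cite{CS09}, Fano manifolds of coindex three \cite{JO}, and Fano threefolds, where Burke and Jovinelly \cite{BJ} combine the results of \cite{BLRT22} with a deformation to general members. We give a theorem in arbitrary dimension which uses no classification.

We work over $\bC$, and the degree of a curve always means its anticanonical degree. For a Fano manifold $X$ and $x\in X$, put
\[
M_D(X,x)=\{f:\bP^1\to X \mid f(\infty)=x,\ \deg f^*(-K_X)=D\}.
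\]
For general $x$ this scheme is smooth of pure dimension $D$, or empty. We write $\Pi_D(X)$ for its set of components. The dominant components of $\Mor(\bP^1,X)$ of degree $D$ correspond to the orbits of monodromy on $\Pi_D(X)$ as $x$ moves.

\begin{defi}
A \emph{line} is a morphism $\ell:\bP^1\to X$ of degree $1$. It is \emph{wild} if it is a singular point of $\Mor(\bP^1,X)$ and $\ell^*T_X$ has a summand of degree at most $-3$. We call $X$ \emph{tame} if its wild lines are contained in a closed subset of codimension at least two.
\end{defi}

A Fano manifold of index at least two has no lines in this sense, so it is tame. A Fano threefold with very ample $-K_X$ is also tame, because its lines have normal bundle $\cO\oplus\cO(-1)$ or $\cO(1)\oplus\cO(-2)$. Our main result is the following.

\begin{theo}\label{theo:main}
Let $\cX\to S$ be a smooth projective family of Fano manifolds over an irreducible variety, and let $D\geq 1$. Let $s\in S$ be any point and let $t\in S$ be a general point. Then specialization defines a surjection
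\[
\mathrm{sp}:\Pi_D(X_s)\longrightarrow \Pi_D(X_t),
\]
compatible with parallel transport of homology classes along a path from $s$ to $t$. If $X_s$ is tame, then $\mathrm{sp}$ is a bijection.
\end{theo}

Nothing is assumed about the dimensions of the spaces of non-free curves, about subvarieties with large Fujita invariant, or about the size of $D$. The Fano condition is needed: $\bP^1\times\bP^1$ has two families of degree $2$ through a general point, while its weak Fano degeneration $\mathbb F_2$ has one.

When there are no curves of small degree, more of the topology is preserved.

\begin{theo}\label{theo:coh}
In the situation of Theorem~\ref{theo:main}, suppose that every rational curve on $X_s$ has degree at least $\iota\geq2$. Let $x_s\in X_s$ and $x_t\in X_t$ be general, and let $\Lambda$ be a field. Then specialization gives a map
\[
H^i(M_D(X_t,x_t),\Lambda)\longrightarrow H^i(M_D(X_s,x_s),\Lambda)
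\]
which is bijective for $i\leq \iota-2$ and injective for $i=\iota-1$.
\end{theo}

Surjectivity also holds for mildly singular limits. For a terminal Fano variety $X$, let $\Pi_D(X)$ be the set of components of the open subscheme of $M_D(X,x)$ formed by the maps to the smooth locus, where $x$ is general.

\begin{theo}\label{theo:terminal}
Let $\cX\to B$ be a flat projective family over a smooth curve, with a relatively ample line bundle that restricts to $-mK$ on every fiber, for some $m>0$. Suppose that $X_0$ is terminal and that the other fibers are smooth. Then for general $t\in B$ specialization defines a surjection $\Pi_D(X_0)\to\Pi_D(X_t)$.
\end{theo}

Two extreme cases of deformation invariance were known in all dimensions. In the smallest degree of a curve through $x$, the space of unparametrized curves through $x$ is smooth and proper, and its invariance is classical; see \cite{Kol96} for the underlying deformation theory. At the other extreme, Beraldo \cite{Ber} showed that the space of based rational curves becomes weakly equivalent to $\Omega^2X$ after one repeatedly glues in a suitable very free curve. Similarly, one-cycles modulo algebraic equivalence are classified by $H_2(X,\bZ)$; see \cite[Corollary 1.8]{TX} and \cite{HW}. These stable statements do not determine the families of a given degree. In connection with Theorem~\ref{theo:terminal}, we recall that the smooth locus of any klt Fano variety contains a free curve by \cite{Xu}.

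We do not know whether tameness can be dropped from Theorem~\ref{theo:main}. For instance, a smooth quintic fourfold with a conical hyperplane section is not tame, and for it we prove only surjectivity.

The proof uses tuples of polynomials which are allowed to have common zeros. These are the based quasi-maps, familiar for homogeneous targets from \cite{FM99} and related to stable maps by a morphism of Givental \cite{Giv96}. A quasi-map remembers where a bubble is attached, but it forgets the bubble. As a result, however large the families of non-free bubbles are, the degenerate quasi-maps have dimension less than $D$. In dimension $D-1$ only two kinds occur, and both come from smooth points of the space of stable maps when $X$ is tame. On the other hand, rescaling the source makes the closure of each family into a cone. So the family has a non-empty limit, and Grothendieck's connectedness theorem at the vertex shows that this limit is connected in codimension one.

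Section~\ref{sec:prelim} collects the spaces and the known results that we use. Section~\ref{sec:boundary} analyzes the degenerate quasi-maps. The three theorems are proved in Section~\ref{sec:special}, and Section~\ref{sec:applications} gives applications.

\

\noindent
{\bf Notation}: A component is an irreducible component. We use the coordinate $z$ on $\bP^1\setminus\{\infty\}$. A map $f$ from $\bP^1$ to a smooth variety $X$ is free if $f^*T_X$ is globally generated; a non-constant free map has degree at least $2$. A subscript $0$ denotes the fiber over a point $0$ of a base curve. The space $M_{D'}(X,x)$ with $D'=0$ consists of the constant map.

\section{Preliminaries}\label{sec:prelim}

We fix $D\geq1$ throughout.

\begin{lemm}\label{lemm:V}
Let $X$ be a terminal Fano variety. There is a closed subset $V\subsetneq X$ containing $\Sing(X)$ with the following properties.
\begin{enumerate}
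\item A non-constant map $g:\bP^1\to X$ of degree at most $D$ whose image is not contained in $V$ has degree at least $2$. It is free if it avoids $\Sing(X)$.
\item For $x\notin V$ and any rational number $D'\leq D$, we have $\dim M_{D'}(X,x)\leq D'$. The maps meeting $\Sing(X)$ form a subset of dimension less than $D'$.
\end{enumerate}
\end{lemm}

\begin{proof}
Take a resolution $X'\to X$ which is an isomorphism over the smooth locus and for which the preimage of $\Sing(X)$ is a divisor. The maps of degree at most $D$ that meet the smooth locus form a scheme of finite type. By noetherian induction, it has a finite stratification such that the universal map lifts to $X'$ over each stratum. So the lifts $g'$ lie in finitely many components of $\Mor(\bP^1,X')$. The non-free members of these components do not sweep out a dense subset \cite[II.3.10]{Kol96}. Let $V$ be the union of $\Sing(X)$ and the closure of the image of this subset.

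If $g$ is non-constant and not contained in $V$, then $g'$ is free, and
\[
2\leq -K_{X'}\cdot g'\leq -K_X\cdot g.
\]
As $X$ is terminal, the second inequality is strict when $g$ meets $\Sing(X)$. The space of based maps to $X'$ has dimension $-K_{X'}\cdot g'$ at $g'$. Both assertions follow.
\end{proof}

\subsection{Quasi-maps and stable maps}\label{subsec:spaces}
Let $B$ be a smooth affine curve. Let $\cX\subset\bP^N\times B$ be a flat family of terminal Fano varieties such that $\cO(1)$ restricts to $-mK$ on each fiber. Suppose that it contains the section $x=(1:0:\dots:0)$. Let $M_B\to B$ be the scheme of based maps of degree $D$, with fibers $M_D(X_b,x(b))$.

Put $d=mD$. Let $A\to B$ be the affine space of tuples $F=(F_0,\dots,F_N)$ of polynomials in $z$, where $F_0$ is monic of degree $d$ and $\deg F_j<d$ for $j>0$. The tuples satisfying the equations of $\cX$ form a closed subscheme. Its open subscheme of tuples without a common zero is $M_B$. The action
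\[
(\lambda\cdot F)(z)=\lambda^dF(z/\lambda)
\]
of $\bG_m$ preserves $M_B$. The coefficient of $z^{d-j}$ has weight $j$, so all the fiber coordinates of $A$ have positive weight.

A genus $0$ stable map to $X_b\times\bP^1$ of bidegree $(D,1)$ has a unique \emph{main component} which maps isomorphically to $\bP^1$. Let $g:\bP^1\to X_b$ be the induced map. The rest of the curve consists of trees attached at distinct points $p_1,\dots,p_k$. We call them \emph{bubbles}. Their degrees $D_1,\dots,D_k$ are positive. Let $\cK\to B$ be the stack of those stable maps which have no bubble at $\infty$ and satisfy $g(\infty)=x$. It contains $M_B$ as an open substack, and it has a quasi-projective coarse space \cite{FP97}.

\begin{theo}[{\cite{Giv96}, \cite[Lemma 2.6]{LLY97}}]\label{theo:givental}
There is a proper morphism $\varphi:\cK\to A$ extending $M_B\subset A$. It sends a stable map as above to
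\begin{equation}\label{eq:phi}
\prod_{i=1}^k(z-p_i)^{mD_i}\cdot g,
\end{equation}
where $g$ is written as a tuple of polynomials without a common zero and with monic first entry.
\end{theo}

The references construct this morphism from the proper stack $\overline M_{0,0}(\bP^N\times\bP^1,(d,1))$ to the projective space of all tuples of binary forms of degree $d$. Among the stable maps with image in $\cX\times\bP^1$, the preimage of $A$ is $\cK$. This gives the form stated here.

Let $\fM$ be the stack of genus $0$ prestable curves $C$ with a map $C\to\bP^1$ of degree one which is an isomorphism near $\infty$. It is smooth, and the singular curves form a normal crossing divisor in it. We write points of $\cK$ as maps $f:C\to X_b$ with $C\in\fM$.

\begin{lemm}\label{lemm:freetree}
Suppose that $f:C\to X_b$ avoids $\Sing(X_b)$ and is free on every component. Then $\cK\to\fM\times B$ is smooth at $f$.
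\end{lemm}

\begin{proof}
Order the components starting from the main one, so that each meets the union of the previous ones in one point. This filters $f^*T_{X_b}(-\infty)$ by globally generated bundles on $\bP^1$ twisted by $\cO(-1)$. Hence the obstruction space $H^1(C,f^*T_{X_b}(-\infty))$ vanishes.
\end{proof}

\subsection{Connectedness}
We use Grothendieck's connectedness theorem in the following form.

\begin{theo}[{\cite[Section 19.2]{BS13}}]\label{theo:groth}
Let $R$ be a complete noetherian local domain and let $\tau$ be an element of its maximal ideal. If $\Spec\, R/(\tau)$ is the union of two closed subsets, neither of which contains the other, then their intersection has dimension at least $\dim R-2$.
\end{theo}

\section{Degenerate quasi-maps}\label{sec:boundary}

In this section we study a single fiber $X=X_0$ of a family as in Section~\ref{subsec:spaces}. We take $V\subset X$ from Lemma~\ref{lemm:V} and assume that the base point $x=x(0)$ is not in $V$.

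A point of $\varphi(\cK_0)$ determines the map $g$, the points $p_i$ and the degrees $D_i$ in \eqref{eq:phi}. Call $p_i$ \emph{movable} if $g(p_i)\notin V$, and \emph{pinned} otherwise. The \emph{type} of the point is the list of the $D_i$, each labeled as movable or pinned. There are finitely many types, and the points of a given type form a constructible set.

\begin{lemm}\label{lemm:dim}
If $p_i$ is movable, then $D_i\geq2$. The points of a given type form a set of dimension at most
\begin{equation}\label{eq:dim}
D-\sum_{p_i\ \mathrm{movable}}(D_i-1)-\sum_{p_i\ \mathrm{pinned}}D_i .
\end{equation}
In particular, the points with $k\geq1$ form a set of dimension less than $D$.
\end{lemm}

\begin{proof}
The bubble at $p_i$ is connected and has positive degree, so one of its non-constant components passes through $g(p_i)$. If $p_i$ is movable, this component has degree at least $2$ by Lemma~\ref{lemm:V}(1).

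By Lemma~\ref{lemm:V}(2), the map $g$ varies in dimension at most $D-\sum D_i$. Each movable point adds at most one dimension. Since $g(\infty)\notin V$, the set $g^{-1}(V)$ is finite, so the pinned points add none.
\end{proof}

For the rest of the section, $X$ is smooth and tame, of dimension $n$. Note that $V$ contains all the lines of $X$.

\begin{lemm}\label{lemm:W}
There is a closed subset $W\subset V$, of codimension at least two in $X$, which contains the wild lines and has the following properties. The set $V\setminus W$ is a smooth divisor in $X\setminus W$. If $\ell$ is a line with $\ell(0)\notin W$, then
\[
\ell^*T_X=P\oplus\cO(-a),\qquad a\geq1,
\]
where $P$ is globally generated and coincides with $\ell^*T_V$ near $0$.
\end{lemm}

\begin{proof}
Put into $W$ the singular locus of $V$, the non-divisorial components of $V$, and the closure of the union of the wild lines. Stratify the scheme of lines by finitely many smooth irreducible varieties, and consider evaluation at $0$ on each stratum. If the image has codimension at least two, add its closure to $W$. Otherwise the stratum dominates a divisorial component of $V$. By generic smoothness it is smooth over a dense open subset of this component, and we add the complement to $W$.

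Now let $\ell(0)=y\notin W$. The values at $0$ of the global sections of $\ell^*T_X$ contain $T_yV$. They do not fill $T_yX$, because a line is not free. So there is exactly one negative summand, and the non-negative part $P$ has fiber $T_yV$ at $0$. After reparametrizing $\ell$, the same argument applies at the points near $0$.
\end{proof}

Call a map $g:\bP^1\to X$ \emph{good} if it avoids $W$ and is transverse to $V\setminus W$. The universal evaluation map on the space of free maps is smooth \cite[II.3.5.4]{Kol96}. By a dimension count and generic smoothness, the good maps are therefore dense among the free maps. Applying the theorem on fiber dimensions to evaluation at $\infty$, we see that a general $x$ satisfies:
\begin{equation}\label{eq:general}
x\notin V,\ \text{and the maps in } M_{D-1}(X,x) \text{ that are not good have dimension at most } D-2.
\end{equation}

\begin{lemm}\label{lemm:line}
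Let $f:C=C_0\cup C_1\to X$ be a point of $\cK_0$ whose main component $g$ is good and whose only bubble is a line $\ell$. Then $\cK_0$ is smooth at $f$.
\end{lemm}

\begin{proof}
Consider the family of curves
\[
\{(z-p)w=\epsilon\}\subset\bP^1_z\times\bP^1_w,\qquad (p,\epsilon)\in\bA^2 .
\]
For $\epsilon=0$ and a suitable $p$ the fiber is $C$, with $C_0=\{w=0\}$ and $C_1=\{z=p\}$. The family is versal for $\fM$ at $C$. So it suffices to prove that the scheme $H\to\bA^2$ of based maps from its fibers to $X$ is smooth at $f$.

Let $y=g(p)=\ell(0)\in V\setminus W$, and write $E=\ell^*T_X=P\oplus\cO(-a)$ as in Lemma~\ref{lemm:W}. The evaluation map
\begin{equation}\label{eq:transverse}
H^0(g^*T_X(-\infty))\oplus H^0(E)\longrightarrow T_yX
\end{equation}
is surjective. Indeed, the second summand maps onto $T_yV$, and the section $dg(\partial_z)$ is transverse to $V$ at $p$. Since $g$ is free, the normalization sequence gives
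\[
H^1(C,f^*T_X(-\infty))\cong H^1(E),
\]
which has dimension $a-1$. Put $h^0=\dim H^0(C,f^*T_X(-\infty))$. By \cite[II.1.7]{Kol96}, the kernel of $T_fH\to T\bA^2$ has dimension $h^0$, and
\begin{equation}\label{eq:lower}
\dim_fH\geq h^0+2-(a-1).
\end{equation}
If $a=1$, this proves that $H$ is smooth at $f$.

Suppose that $a\geq2$. We claim that $d\epsilon$ vanishes on $T_fH$. If not, $f$ has a deformation $\tilde f$ over $\bC[\epsilon]/(\epsilon^2)$ in which the node has the equation $uw=\epsilon$. Away from $w=0$ the family of curves is a product with coordinate $w$. There we can write $\tilde f=\ell+\epsilon v$, where $v$ is a section of $E$ over $C_1\setminus\{0\}$.

Let $h$ be a local equation of $V$ at $y$. The function $h\circ f$ vanishes on $C_1$ and has a simple zero on $C_0$. So in the completed local ring $\bC[[u,w]]/(uw)^2$ we have
\[
h\circ\tilde f=u\,\alpha(u)+uw\,\gamma(u,w),\qquad \alpha(0)\neq0.
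\]
Substituting $u=\epsilon/w$ gives
\[
dh(v)=\frac{\alpha(0)}{w}+\gamma(0,w).
\]
Near $0$ the form $dh$ trivializes $E/P\cong\cO(-a)$. Thus $v$ induces a non-zero rational section of $\cO(-a)$ whose only pole is simple. This forces $a\leq1$, and the claim follows.

If $a=2$, the claim gives $\dim T_fH\leq h^0+1$. By \eqref{eq:lower}, $H$ is smooth at $f$.

If $a\geq3$, then $\Mor(\bP^1,X)$ is smooth at $\ell$, because $\ell$ is not contained in $W$ and so is not wild. Near $f$, the closed subscheme $H'=\{\epsilon=0\}$ of $H$ is the fiber product
\[
(M_{D-1}(X,x)\times\bA^1)\times_X\Mor(\bP^1,X).
\]
Both factors are smooth there, and they are transverse by \eqref{eq:transverse}. Hence $H'$ is smooth at $f$. The claim says that $T_fH=T_fH'$. Therefore
\[
\dim T_fH=\dim_fH'\leq\dim_fH,
\]
and $H$ is smooth at $f$.
\end{proof}

\begin{prop}\label{prop:smooth}
Suppose that $X$ is smooth and tame and that $x$ satisfies \eqref{eq:general}. There is a closed subset $\Sigma\subset A_0$ of dimension at most $D-2$ such that $\cK_0$ is smooth outside $\varphi^{-1}(\Sigma)$.
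\end{prop}

\begin{proof}
All degrees are now integers. The number \eqref{eq:dim} exceeds $D-2$ only in the following cases:
\begin{enumerate}
\item there is no bubble;
\item there is one bubble, of degree $2$, at a movable point;
\item there is one bubble, of degree $1$, at a pinned point.
\end{enumerate}
Let $\Sigma$ be the closure of the set consisting of the points of all other types, together with the points of type (3) for which $g$ is not good. Then $\dim\Sigma\leq D-2$ by Lemma~\ref{lemm:dim} and \eqref{eq:general}.

Let $f$ be a stable map with $\varphi(f)\notin\Sigma$. In case (2) the bubble contains a free component of degree at least $2$, which must be its only non-constant component. In case (3) the bubble also has just one non-constant component. In both cases stability excludes contracted components in the bubble. So Lemma~\ref{lemm:freetree} applies in cases (1) and (2), and Lemma~\ref{lemm:line} applies in case (3).
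\end{proof}

\section{Specialization of families of rational curves}\label{sec:special}

We return to a family $\cX\to B$ as in Section~\ref{subsec:spaces}. Let $0\in B$, and assume that $x(0)$ lies outside the subset $V\subset X_0$. Assume also that for $b\neq0$ the fiber $X_b$ is smooth, and that all rational curves of degree at most $D$ through $x(b)$ are free.

Let $M_B^\circ\subset M_B$ be the open subscheme of maps that avoid $\Sing(X_0)$. It is smooth over $B$ of relative dimension $D$. Hence its components are disjoint, and each of them dominates $B$.

\begin{theo}\label{theo:local}
Let $\cM$ be a component of $M_B^\circ$ with geometrically irreducible generic fiber.
\begin{enumerate}
\item The fiber $\cM_0$ is non-empty.
\item If $X_0$ is smooth and tame and $x(0)$ satisfies \eqref{eq:general}, then $\cM_0$ is irreducible.
\end{enumerate}
\end{theo}

\begin{proof}
Let $Q$ be the normalization of the closure of $\cM$ in $A$. It is an affine variety of dimension $D+1$, and it contains the smooth variety $\cM$ as an open subset. The action of $\bG_m$ lifts to $Q$. Since the weights on $A$ are positive, we get a grading
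\[
\cO(Q)=\bigoplus_{j\geq0}R_j
\]
in which $R_0$ is finite over $\cO(B)$. The field $\bC(B)$ is algebraically closed in $\bC(Q)$, so $R_0=\cO(B)$. It follows that $Q_0$ is a non-empty cone with a single vertex $o$. Every component of $Q_0$ is stable under $\bG_m$, and hence contains $o$. As $Q_0$ is a Cartier divisor, it has pure dimension $D$.

Since $\varphi$ is proper, the image of $Q_0$ in $A_0$ lies in $\varphi(\cK_0)$. Since $\cM$ is closed in $M_B^\circ$, a point of $Q_0\setminus\cM_0$ maps either to a point with $k\geq1$ or to a map meeting $\Sing(X_0)$. Lemmas~\ref{lemm:dim} and \ref{lemm:V}(2) give $\dim(Q_0\setminus\cM_0)<D$. Therefore $\cM_0$ is dense in $Q_0$. This proves (1). It also shows that $D\geq2$.

For (2), suppose that the smooth scheme $\cM_0$ is the disjoint union of two non-empty closed subsets $M'$ and $M''$. Their closures $T'$ and $T''$ cover $Q_0$, contain $o$, and have no common component. The completion of the normal local ring $\cO_{Q,o}$ is a domain of dimension $D+1$. Theorem~\ref{theo:groth}, applied to a uniformizer of $B$ at $0$, gives
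\[
\dim(T'\cap T'')\geq D-1 .
\]
So we can choose $q\in T'\cap T''$ whose image in $A_0$ lies outside the set $\Sigma$ of Proposition~\ref{prop:smooth}.

Let $K$ be the normalization of the closure of $\cM$ in the coarse space of $\cK$. The morphism $K\to Q$ induced by $\varphi$ is proper and birational. By Zariski's main theorem, its fiber $K_q$ is connected. By properness, $K_q$ meets the closures of both $M'$ and $M''$ in $K$.

The image of $K_q$ in the topological space of $\cK_0$ is therefore connected, and it meets the closures of $M'$ and $M''$ in $\cK_0$. These two closures are unions of components of $\cK_0$ with no component in common, because $M'$ and $M''$ are disjoint open subsets. But the image of $K_q$ lies in the smooth locus of $\cK_0$, where distinct components are disjoint. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo:main} and \ref{theo:terminal}]
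We treat both theorems together, writing $S$ for the base and $s$ for the special point. Choose a dense open subset $\cU\subset\cX$, contained in the union of the smooth fibers, with two properties. First, every rational curve of degree at most $D$ which lies in a fiber and meets $\cU$ is free. Second, in each degree at most $D$, evaluation at $\infty$ on the relative space of maps is a topological fiber bundle over $\cU$. The first property can be arranged by \cite[II.3.10]{Kol96}, and the second by \cite[Corollaire 5.1]{Ver76}.

Let $x_t\in\cU$ lie over $t$, and let $x_s\in X_s$ be general. Let $B$ be the normalization of an irreducible curve in $\cX$ through $x_s$ and $x_t$, with points $0$ and $b$ over them. Pull the family back to $B$; it acquires a tautological section $x$. Delete the finitely many points other than $0$ that do not map to $\cU$. After replacing $B$ by a finite cover, we may assume that, in each degree at most $D$, all components of $M_B^\circ$ have geometrically irreducible generic fibers.

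Over $B\setminus\{0\}$ the scheme $M_B^\circ$ is a fiber bundle. Hence its components correspond bijectively to the elements of $\Pi_D(X_t)$. We define $\mathrm{sp}$ by sending a component of the fiber over $0$ to the component of $M_B^\circ$ that contains it. For a smooth family this respects parallel transport along a path in $B$ from $0$ to $b$, because the homology class of a map is locally constant.

Near $0$ the family can be embedded as in Section~\ref{subsec:spaces}. Theorem~\ref{theo:local}(1) says that $\mathrm{sp}$ is surjective. Theorem~\ref{theo:local}(2) says that it is injective when $X_s$ is smooth and tame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:coh}]
We use the same curve $B$, so $M_B=M_B^\circ$. Let $j:M_B\to A$ be the inclusion, and let $\psi$ denote nearby cycles at $0$. Put $\Psi=\psi(Rj_*\Lambda)$. For the perverse $t$-structure, $Rj_*$ is left exact and $\psi[-1]$ is exact \cite[Chapter X]{KS90}. As $M_B$ is smooth of dimension $D+1$, we obtain $\Psi\in{}^pD^{\geq D}(A_0)$. Since $M_B\to B$ is smooth, there is a base change morphism
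\[
\rho:\Psi\longrightarrow Rj_{0*}\psi(\Lambda)=Rj_{0*}\Lambda .
\]

Let $Z\subset A_0$ be the closure of the set of points of $\varphi(\cK_0)$ with $k\geq1$, other than those with a single bubble of degree $\iota$ at a movable point. It is disjoint from $M_D(X_s,x_s)$. Every $D_i$ is at least $\iota$, and $2(\iota-1)\geq\iota$. So Lemma~\ref{lemm:dim} gives $\dim Z\leq D-\iota$.

A stable map over $A_0\setminus Z$ has at most one bubble. If it has one, that bubble is irreducible, free, and birational onto its image. By Lemma~\ref{lemm:freetree}, near such a point $\cK$ is a manifold which is smooth over $B$, and $\cK\setminus M_B$ is a divisor which is smooth over $B$. There nearby cycles commute with the direct image of $\Lambda$ from $M_B$. They also commute with the proper direct image $R\varphi_*$. Hence $\rho$ is an isomorphism outside $Z$.

The complex $Rj_{0*}\Lambda$ is the direct image of its restriction to $A_0\setminus Z$. Writing $e:Z\to A_0$ for the inclusion, we thus have a distinguished triangle
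\[
e_*e^!\Psi\longrightarrow\Psi\stackrel{\rho}{\longrightarrow}Rj_{0*}\Lambda .
\]
The complex $e^!\Psi$ lies in ${}^pD^{\geq D}(Z)$. So its cohomology sheaves vanish in degrees below $D-\dim Z$, and in particular below $\iota$. On stalks, $\rho$ is therefore bijective in degrees at most $\iota-2$ and injective in degree $\iota-1$.

It remains to compute the stalks at the origin of $A_0$. The Euclidean norm of the fiber coordinates of $A$ is strictly increasing along the orbits of $\bR_{>0}\subset\bG_m$ in $M_B$. Thus, over any subset of $B$, the part of $M_B$ of norm less than a given positive number is homotopy equivalent to the whole. It follows that the stalk of $Rj_{0*}\Lambda$ computes $H^*(M_D(X_s,x_s),\Lambda)$. Likewise, the stalk of $\Psi$ computes the cohomology of the pullback of $M_B$ to the universal cover of a small punctured disc. Since $M_B$ is a fiber bundle over $B\setminus\{0\}$, this is $H^*(M_D(X_t,x_t),\Lambda)$.
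\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Irreducibility and Geometric Manin's conjecture}

Theorem~\ref{theo:main} allows one to test irreducibility on a single member of a family. This member may be general or as special as one likes.

\begin{coro}\label{coro:irr}
Let $X$ and $X'$ be fibers of a smooth projective family of Fano manifolds over an irreducible variety, with $X'$ tame. Suppose that each homology class of degree $D$ on $X$ carries at most one family of rational curves through a general point. Then the same holds on $X'$. Consequently, for each class $\beta$ of degree $D$, the scheme $\Mor(\bP^1,X',\beta)$ has at most one dominant component, and the general fiber of its evaluation map is irreducible.
\end{coro}

\begin{proof}
Compare both fibers with a general fiber $X_t$. The map $\Pi_D(X)\to\Pi_D(X_t)$ is surjective, the map $\Pi_D(X')\to\Pi_D(X_t)$ is bijective, and both respect homology classes.
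\end{proof}

Accumulating components cause no difficulty, since they are counted along with the others. We illustrate this with the threefolds of \cite{ST22}. In dimension three, conclusions of this kind are also available from the classification in \cite{BJ}.

\begin{coro}
Let $X$ be any smooth Fano threefold with $\mathrm{Pic}(X)=\bZ H$, $-K_X=2H$ and $H^3=1$, and let $d\geq2$. Exactly one dominant component of $\Mor(\bP^1,X)$ of $H$-degree $d$ has a general member that is not a multiple cover of an $H$-line. The general fiber of its evaluation map is irreducible.
\end{coro}

\begin{proof}
These threefolds are the smooth sextics in $\bP(1,1,1,2,3)$. So they form an irreducible family, and all of them are tame. Each element of $\Pi_2(X)$ is the set of based parametrizations of one pointed $H$-line. By Theorem~\ref{theo:main}, the number $r$ of these elements does not depend on $X$. The based $d$-fold covers of one such curve form an irreducible set of dimension $2d$. They therefore account for $r$ elements of $\Pi_{2d}(X)$.

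For general $X$, \cite[Theorem 1.1]{ST22} states that there is exactly one component of the space of stable maps besides that of covers of $H$-lines. The proof of that theorem shows, using \cite[Theorem 1.3]{BLRT22}, that its general evaluation fiber is irreducible. Hence $\#\Pi_{2d}(X)=r+1$ for general $X$. By Theorem~\ref{theo:main}, this holds for every $X$.
\end{proof}

\subsection{Movable Bend and Break}

Let $X$ be a Fano manifold, let $M'\in\Pi_{D'}(X)$ and $M''\in\Pi_{D''}(X)$, and put $D=D'+D''$. Take a constant main component with value $x$, and attach a member of $M'$ at $z=0$ and a member of $M''$ at $z=1$, each by its base point. By Lemma~\ref{lemm:freetree}, this stable map lies in the closure of a unique component $M'*M''\in\Pi_D(X)$, which does not depend on the chosen members. A pointed form of the Movable Bend and Break property of \cite{BLRT22} asks that every element of $\Pi_D(X)$ be such a product.

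\begin{coro}
The maps $\mathrm{sp}$ in degrees at most $D$ commute with $*$. In particular, if every element of $\Pi_D$ is a product for one member of a smooth family of Fano manifolds over an irreducible variety, then the same holds for every tame member.
\end{coro}

\begin{proof}
Use the curve $B$ from the proof of Theorem~\ref{theo:main}. Let $\cM'$ and $\cM''$ be the components over $B$ that contain $M'$ and $M''$. The scheme $\cM'\times_B\cM''$ is irreducible, since it is smooth over $B$ with irreducible generic fiber. The gluing construction maps it to the locus where $\cK\to\fM\times B$ is smooth. So its image lies in the closure of a single component of $M_B$. Restricting to the fibers over $0$ and $b$ gives $\mathrm{sp}(M'*M'')=\mathrm{sp}(M')*\mathrm{sp}(M'')$. The second assertion follows as in Corollary~\ref{coro:irr}.
\end{proof}

\subsection{Toric degenerations}

Theorem~\ref{theo:terminal} gives explicit bounds that are valid in every degree.

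\begin{coro}
In the situation of Theorem~\ref{theo:terminal}, suppose that $X_0$ is toric, and let $v_1,\dots,v_r$ be the primitive generators of the rays of its fan. Then
\[
\#\Pi_D(X_t)\leq\#\Big\{(a_i)\in\bZ_{\geq0}^r\ \Big|\ \sum a_iv_i=0,\ \sum a_i=D\Big\}.
\]
The same bound holds for every tame smooth fiber.
\end{coro}

\begin{proof}
Let $E_i$ be the toric divisors, and take $x$ in the torus. For a based map $f$ of degree $D$ to the smooth locus of $X_0$, the degrees $a_i$ of the divisors $f^*E_i$ satisfy the displayed equations. These divisors determine $f$, because the pullback of a character is determined by its divisor and its value at $\infty$.

Thus the maps with given $(a_i)$ inject into $\prod_i\mathrm{Sym}^{a_i}\bA^1=\bA^D$. They form a scheme of pure dimension $D$, so each of its components has dense image, and there is at most one component. The bound now follows from Theorem~\ref{theo:terminal}, and the last assertion from Theorem~\ref{theo:main}.
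\end{proof}

\end{document}
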